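\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{hypo}[theorem]{Hypothesis}

\newcommand{\R}{{\mathbb R}}
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\ol}{\overline}
\newcommand{\ti}{\tilde}
\newcommand{\I}{\mathrm{i}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\eps}{\varepsilon}
\newcommand{\lam}{\lambda}
\newcommand{\gam}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\hr}{\hat\rho}

\numberwithin{equation}{section}

\begin{document}

\title[Stability of the Absolutely Continuous Spectrum]
{A Necessary and Sufficient Condition for $\ell^p$ Stability of the Absolutely
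Continuous Spectrum of Jacobi Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
We determine when the absolutely continuous spectrum of a Jacobi operator survives
every $\ell^p$ perturbation of the potential, $1<p\le2$, at the energies where the
unperturbed solutions are bounded. This happens if and only if certain local reflection
coefficients, computed in the first Born approximation, are square summable. For
recurrent backgrounds, in particular almost periodic ones, the condition becomes a
Bessel inequality for the squared solutions if $p=2$ and a bound for their sums over
intervals if $p<2$. For reflectionless backgrounds it holds if the gap lengths are in
$\ell^{2/(p+1)}$. This exponent is optimal, and every number in $(1,2]$ is the critical
value of $p$ for some limit-periodic background.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this paper is the persistence of absolutely continuous spectrum when a
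Jacobi operator $H_0$, the background, is perturbed by a slowly decaying potential $V$.
We find a condition on $H_0$ which is both necessary and sufficient.

For $V\in\ell^1$ persistence holds on every background by the Kato--Rosenblum theorem.
Under a first moment condition one can go on to a complete direct and inverse
scattering theory, as Egorova, Michor, and Teschl \cite{emt} did for steplike
quasi-periodic finite-gap backgrounds. For slower power decay, Kiselev \cite{kis} and
Christ and Kiselev \cite{ck} gave sufficient conditions involving integral operators
built from the squares of the background solutions. The class $\ell^2$ was reached by
means of trace formulas: by Deift and Killip \cite{dk} for a constant background, by
Killip \cite{ki} for a periodic one (see also \cite{dks}), and by Yuditskii \cite{yu}
for a finite-gap one. Kiselev, Last, and Simon \cite{kls} conjectured that $\ell^2$
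suffices on every background, and Breuer and Last \cite{bl} proved a random version at
the energies with bounded solutions. For decaying perturbations of quasi-periodic
operators with infinitely many gaps see \cite{dlyz}.

The trace formulas just mentioned depend on the finite-gap structure, and the conditions
of \cite{kis}, \cite{ck} are only sufficient. This leaves the question of which property
of the background decides the matter. It also governs the steplike case, since the two
half-lines contribute to the absolutely continuous spectrum separately.

Our answer is as follows. On a finite interval $J$ the equation $H_0\psi=\lam\psi$ has
an essentially unique complex solution $\psi_J$ with unit current and
$\sum_J\psi_J^2=0$. A set of energies with bounded solutions stays in the absolutely
continuous spectrum under all $\ell^p$ perturbations if and only if
\[
\sum_k\Big|\sum_{n\in J_k}V(n)\psi_{J_k}(\lam,n)^2\Big|^2<\infty
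\]
almost everywhere on this set, whenever $V\in\ell^p$ and the $J_k$ are disjoint
intervals with $\sum_k|J_k|^{1-p}<\infty$ and $\sum_{J_k}|V|\le1$
(Theorem~\ref{thmmain}). Thus a nonlinear problem is equivalent to a linear one. For
recurrent backgrounds and $p<2$ the perturbation disappears from the criterion
altogether (Theorem~\ref{thmrec}). For reflectionless backgrounds we obtain the sharp
condition on the summability of the gap lengths (Theorems~\ref{thmgap} and
\ref{thmex}). In particular, the conjecture of \cite{kls} needs an additional
assumption, and at the energies with bounded solutions we identify it exactly.

We only perturb the diagonal, and we say nothing about energies with unbounded
solutions. These can carry absolutely continuous spectrum \cite{av}. They are
negligible for that spectrum if, for instance, the background is an analytic
one-frequency Schr\"odinger operator \cite[Theorem~1.2]{afk}.

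Several ingredients have earlier sources. Harmonic functions on subdomains of the
half-plane were used to localize trace formulas in \cite{ki}, and together with
slowly varying frames by Denisov \cite{de}. Gram matrices of solutions go back to
Jitomirskaya and Last \cite{jl}. A square summed local oscillation appears in the
Szeg\H{o} theorem of Bessonov and Denisov \cite{bd} for canonical systems. Our necessity
proof uses Furstenberg's unitary representation \cite{fu}, quantitatively as in
\cite{svw}, and our examples use sparse barriers as in Pearson \cite{pe}.

Section~\ref{secBG} collects the facts about the background that we need. In
Section~\ref{secSD} we introduce the local scattering data and state the criterion.
Its necessity is proved in Section~\ref{secNEC} and its sufficiency in
Section~\ref{secSUF}. Section~\ref{secREC} treats recurrent backgrounds and
Section~\ref{secGAP} reflectionless ones.

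\section{Background operators}
\label{secBG}

Standard facts on Jacobi operators are taken from \cite{tjac}. Let $a>0$ and $b$ be
real sequences on $\Z$ with $a$, $a^{-1}$, $b$ bounded, and set
\be
H_0f(n)=a(n)f(n+1)+a(n-1)f(n-1)+b(n)f(n),\qquad H=H_0+V,
\ee
with $V$ real and bounded. For $\lam\in\R$ and a complex sequence $W$ consider
\be\label{eqW}
H_0u=(\lam+W)u.
\ee
The equation $Hu=zu$ is the case $W=z-\lam-V$. We associate with a solution
\[
x_n(u)=-a(n)\frac{u(n+1)}{u(n)},\qquad
[u]_n=-a(n)\im\big(u(n+1)\ol{u(n)}\big)=|u(n)|^2\im x_n(u).
\]
Then
\be\label{step}
x_{n-1}=\frac{-a(n-1)^2}{x_n+\lam+W(n)-b(n)},\qquad
[u]_{n-1}=[u]_n+\im W(n)\,|u(n)|^2.
\ee
If $\im W\ge0$, the map $x_n\mapsto x_{n-1}$ sends $\C_+$ into itself and its inverse
sends $\C_-$ into itself. On $\C_+$ we use the metric $d(x,x')=|x-x'|/|x-\ol{x'}|$,
which no holomorphic self-map increases.

For $z\in\C_+$ let $u_\pm(z)$ be the solutions of $Hu=zu$ which are square summable
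near $\pm\infty$, so that $x_n(u_\pm)\in\C_\pm$. Let $\Sigma_\pm(H)$ be the set of
$\lam$ at which $x_n(u_\pm)$ has a nontangential limit in $\C_\pm$. It does not depend
on $n$ and is an essential support of the absolutely continuous spectrum of the
corresponding half-line operator. For $H$ itself $\Sigma_+\cup\Sigma_-$ is an essential
support, with multiplicity two on $\Sigma_+\cap\Sigma_-$. We call a measurable set $A$
\emph{$p$-stable} if
\[
|A\setminus\Sigma_+(H_0+V)|=0\quad\text{for every real }V\in\ell^p.
\]

We use two known results on boundary behavior.

(F1) For any sequence $n_j\to\infty$, the transfer matrices of $H$ from $0$ to $n_j$
have a bounded subsequence for a.e.\ $\lam\in\Sigma_+(H)$ \cite[Theorem~1.2]{ls}. (This
is Fatou's lemma for the orthonormal polynomials of the first and second kind.)

(F2) Let $\mathcal C_\lam=\{z\in\C_+:|z-\lam|\le2\im z\}$. Suppose $F$ is holomorphic in
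$\C_+$ and, for each $\lam\in A$, $\re F$ is bounded below on $\mathcal C_\lam$ near
$\lam$. Then $F$ has a finite nontangential limit a.e.\ on $A$. This follows from
Plessner's theorem \cite[Section~6.4]{po}.

Let $\B$ be the set of $\lam\in\R$ for which all solutions of $H_0u=\lam u$ are bounded
on $\N$. It is the union of the compact sets $\B_M$ on which all transfer matrices of
$H_0$ between sites $n,m\ge0$ have norm at most $M$. When $\lam\in\B_M$, the constants
$c,C>0$ depend only on $M$ and the bounds for $a$, $a^{-1}$, $b$, unless stated otherwise.

A solution $\psi$ of $H_0\psi=\lam\psi$ is \emph{normalized} if $[\psi]_n=1$. Any other
normalized solution is $\psi'=\alpha\psi+\beta\ol\psi$ with $|\alpha|^2-|\beta|^2=1$, and
\[
d(\psi,\psi'):=d(x_n(\psi),x_n(\psi'))=|\beta/\alpha|
\]
is independent of $n$. A normalized solution is \emph{tame} if $|\psi|\le C$ on
$\N\cup\{0\}$. Then $|\psi|\ge c$ as well.

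Fix a normalized $\psi$ and put $\om_n=x_n(\psi)$. For a solution of \eqref{eqW} define
$A_n$, $B_n$ by $u(j)=A_n\psi(j)+B_n\ol{\psi(j)}$, $j=n,n+1$. Variation of constants
gives
\be\label{voc}
\binom{A_{n-1}}{B_{n-1}}=(1+W(n)N_n)\binom{A_n}{B_n},\qquad
N_n=\frac1{2\I}\begin{pmatrix}|\psi(n)|^2&\ol{\psi(n)}^2\\
-\psi(n)^2&-|\psi(n)|^2\end{pmatrix}.
\ee
Since $N_n^2=0$, these matrices have determinant one. For real $W$ they lie in
$SU(1,1)$. Moreover,
\[
[u]_n=|A_n|^2-|B_n|^2,\qquad
X_n:=\frac{B_n}{A_n}=-\frac{\psi(n)}{\ol{\psi(n)}}\,\frac{x_n-\om_n}{x_n-\ol{\om_n}}.
\]
So $X_n$ is a disc coordinate for $x_n$, and $|X_n|=d(x_n,\om_n)$. Finally, the pair
$(B_n,A_n)$ satisfies \eqref{voc} in the direction of increasing $n$, with $\psi$
replaced by $\ol\psi$. Every estimate derived from \eqref{voc} therefore has a
\emph{mirror image}, in which the ends of the interval are exchanged and $x_n\in\C_+$ is
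replaced by $\ol{x_n}$ with $x_n\in\C_-$.

\section{Local scattering data}
\label{secSD}

An interval will always be a finite interval $J\subset\Z$ with $|J|\ge2$. We write
$e_J=\chi_J/|J|$. Among the normalized solutions, $\sum_J|\psi|^2$ has a minimizer
$\psi_J$. Expanding $\sum_J|\alpha\psi_J+\beta\ol{\psi_J}|^2$ shows that
$\sum_J\psi_J^2=0$, and hence, for every normalized $\psi$,
\be\label{bal}
\frac{|\sum_J\psi^2|}{\sum_J|\psi|^2}=\frac{2d(\psi,\psi_J)}{1+d(\psi,\psi_J)^2}.
\ee
Thus $\psi_J$ is unique up to a phase, which we fix by $\psi_J(0)>0$. By minimality
it is tame if $\lam\in\B_M$ and $J\subset\N$.

A \emph{test pair} $(J,U)$ consists of an interval $J$ and a real sequence $U$ supported
in $J$ with $\|U\|_1\le1$. Its \emph{local reflection coefficient} is
\be
r_J(U)=r_J(U,\lam)=\sum_{n\in J}U(n)\psi_J(\lam,n)^2.
\ee
By \eqref{voc} this is, up to a constant factor, the Born approximation to the
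reflection caused by $U$. The modulus $|r_J(U)|$ depends only on $\lam$, $U$, and the
coefficients of $H_0$ on and next to $J$, and it does so continuously. For tame $\psi$,
\eqref{bal} yields
\begin{gather}\label{cmp1}
c\,d(\psi,\psi_J)\le\Big|\sum e_J\psi^2\Big|\le C\,d(\psi,\psi_J),\\ \label{cmp2}
|r_J(U)|\le C\Big|\sum U\psi^2\Big|+C\Big|\sum e_J\psi^2\Big|.
\end{gather}

A sequence of test pairs $(J_k,U_k)$ is \emph{$p$-admissible} if the $J_k$ are disjoint
subsets of $\N$ and
\[
\sum_k\big(|J_k|^{1-p}+\|U_k\|_p^p\big)<\infty.
\]
Note that $|J|^{1-p}=\|e_J\|_p^p$. For a measurable set $A\subset\B$ we consider the
following condition.

\begin{hypo}\label{H}
For every $p$-admissible sequence,
$\sum_k|r_{J_k}(U_k,\lam)|^2<\infty$ for a.e.\ $\lam\in A$.
\end{hypo}

\begin{theorem}\label{thmmain}
Let $1<p\le2$. A measurable set $A\subset\B$ is $p$-stable if and only if it satisfies
Hypothesis~\ref{H}.
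\end{theorem}

The two directions are Theorems~\ref{thmnec} and \ref{thmsuf}. For a constant background
and $p=2$ the hypothesis follows from \eqref{cmp2} and Parseval's identity, and we
recover the discrete Deift--Killip theorem. For $p>2$ the hypothesis fails at every
$\lam\in\B$: take $|J_k|=2^k$ and let $U_k$ equal $k^{-1/2}$ at a single site. By
Theorem~\ref{thmnec}, no subset of $\B$ of positive measure is then $p$-stable.

The hypothesis is preserved under averaging.

\begin{lemma}\label{lemav}
Assume Hypothesis~\ref{H}. Let $(J_k,U_{k,i})$ be test pairs with disjoint
$J_k\subset\N$, and let $\pi_{k,i}\ge0$ satisfy $\sup_k\sum_i\pi_{k,i}<\infty$ and
$\sum_{k,i}\pi_{k,i}(|J_k|^{1-p}+\|U_{k,i}\|_p^p)<\infty$. Then
$\sum_{k,i}\pi_{k,i}|r_{J_k}(U_{k,i})|^2<\infty$ a.e.\ on $A$.
\end{lemma}

\begin{proof}
We may assume $\sum_i\pi_{k,i}\le1$. Independently for each $k$, select $(J_k,U_{k,i})$
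with probability $\pi_{k,i}$, and select nothing otherwise. The result is almost surely
$p$-admissible. By Fubini's theorem, for a.e.\ $\lam\in A$ the random series
$\sum|r|^2$ converges almost surely. Its terms are independent, nonnegative, and
uniformly bounded, so the sum of their expectations is finite.
\end{proof}

\section{Necessity of the condition}
\label{secNEC}

\begin{theorem}\label{thmnec}
Let $p>1$, let $(J_k,U_k)$ be $p$-admissible, and let
$D=\{\lam\in\B:\sum_k|r_{J_k}(U_k,\lam)|^2=\infty\}$. Then there is a real
$V\in\ell^p(\N)$ with $|D\cap\Sigma_+(H_0+V)|=0$.
\end{theorem}

The potential will be random. To a test pair $(J,U)$ with $J=(m,m']$ we attach the
following random potential $P$. With probability $1/3$ let $P=0$. Otherwise choose
$U'\in\{U,e_J\}$ with equal probabilities, choose $t=2^{-j}$ with probability $2^{-j}$,
$j\ge1$, choose $l\in[m,m']$ with probability proportional to
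\[
\kappa_l=|U'(l)|+|U'(l+1)|+\delta_{lm},
\]
and let $P=tU'\chi_{(l,m']}$. Let $g\in SU(1,1)$ be the product of the matrices
\eqref{voc} over $J$ with $W=-P$. It acts on the unit circle through the coordinate $X$.
Let $\pi(g)\xi=|(g^{-1})'|^{1/2}\,\xi\circ g^{-1}$ be the associated unitary operator on
$L^2$ of the circle with normalized arc length.

\begin{lemma}\label{lemgap}
For $\lam\in\B_M$ and $J\subset\N$ we have $\|\E\pi(g)\|\le1-c|r_J(U)|^2$.
\end{lemma}

\begin{proof}
A change of $\psi$ conjugates $g$ by a fixed element of $SU(1,1)$, so we are free to
choose $\psi$. Fix $t=2^{-j}$, small in terms of $M$. Let $g_0$ be the value of $g$
for $P=te_J$, which occurs with probability at least $c$. With respect to $\psi_J$,
\[
g_0=1+\frac{\I ts}{2}\begin{pmatrix}1&0\\0&-1\end{pmatrix}+O(t^2),\qquad
s=\sum e_J|\psi_J|^2\in[c,C].
\]
So $g_0$ is elliptic, with a fixed point at distance $O(t)$ from the origin. We choose
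$\psi$ such that this point becomes the origin. Then $\psi$ is tame and $g_0$ rotates
the circle by an angle in $[c,\pi/2]$.

Let $\|\xi\|=1$ and $\eps(g)=\|\pi(g)\xi-\xi\|$. If $g'$ is an independent copy of $g$,
then, since $g'=1$ with probability at least $1/3$,
\be\label{var}
\|\E\pi(g)\xi\|^2=1-\tfrac12\E\|\pi(g)\xi-\pi(g')\xi\|^2\le1-\tfrac16\E\,\eps(g)^2.
\ee
We first show that
\be\label{g21}
|g_{21}|\le C\eps(g)+C\eps(g_0).
\ee
Let $\nu$ be the probability measure with density $|\xi|^2$ and $\nu_i=\int X^i\,d\nu$.
For bounded $\phi$ we have $|\int(\phi\circ g-\phi)\,d\nu|\le2\|\phi\|_\infty\eps(g)$.
Applying this to $g_0$ gives $|\nu_1|+|\nu_2|\le C\eps(g_0)$. As $g$ is bounded, we may
assume $|\nu_2|\le1/2$. Write $g(X)=\e^{\I\theta}(X+\beta)/(1+\ol\beta X)$, so that
$|g_{21}|\le C|\beta|$. With $\ol\beta X=|\beta|\e^{\I\varphi}$,
\[
\re\Big(\frac{\ol\beta}{|\beta|}\Big(\frac{X+\beta}{1+\ol\beta X}-X\Big)\Big)
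=\frac{2|\beta|\sin^2\varphi}{|1+|\beta|\e^{\I\varphi}|^2}
\ge\frac{|\beta|}2\sin^2\varphi.
\]
Since $\int\sin^2\varphi\,d\nu\ge(1-|\nu_2|)/2\ge1/4$, integration gives
$|\beta|/8\le2|\nu_1|+2\eps(g)$. This proves \eqref{g21}.

Now fix $U'\in\{U,e_J\}$. Let $\alpha_l$ and $\beta_l$ be the entries $g_{11}$ and
$g_{21}$ for $P=tU'\chi_{(l,m']}$, and put $S_l=\sum_{j>l}U'(j)\psi(j)^2$. By
\eqref{voc},
\[
\beta_l=\frac t{2\I}\sum_{j>l}U'(j)\big(\psi(j)^2\alpha_j+|\psi(j)|^2\beta_j\big),\qquad
|\alpha_j-\alpha_{j-1}|\le Ct|U'(j)|,\qquad|\alpha_j|\ge1,
\]
with $C$ independent of $t$. Summation by parts gives
$\sum_{j>l}U'\psi^2\alpha_j=S_l\alpha_l+\sum_{j>l}S_{j-1}(\alpha_j-\alpha_{j-1})$. Hence
\[
t|S_l|\le2|\beta_l|+Ct^2\sum_j\kappa_j|S_j|+Ct\sum_j\kappa_j|\beta_j|.
\]
Multiply by $\kappa_l$, sum over $l$, and use $\sum\kappa_l\le3$. For small $t$ the
middle term is absorbed, and we get $t|S_m|\le C\sum_l\kappa_l|\beta_l|$. Thus
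$|\sum U'\psi^2|\le C\,\E|g_{21}|$ for both choices of $U'$. By \eqref{cmp2} and
\eqref{g21}, $|r_J(U)|^2\le C\,\E\,\eps(g)^2$, and \eqref{var} finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thmnec}]
Order the $J_k$ from left to right, and let $V$ be the sum of independent potentials
attached to $(J_k,U_k)$. Then $|V|\le\sum_k(|U_k|+e_{J_k})\in\ell^p$. Fix $\lam\in D$
and a normalized $\psi$. The norm of $G_k=g_1\cdots g_k$ is comparable to the norm of
the transfer matrix of $H$ from $0$ to $\max J_k$. Since
$\langle1,\pi(G)1\rangle\ge\|G\|^{-1}$, Lemma~\ref{lemgap} gives
\[
\E\|G_k\|^{-1}\le\prod_{i\le k}\big(1-c|r_{J_i}(U_i)|^2\big)\to0.
\]
So the norms of these transfer matrices tend to infinity in measure on the product of
the bounded set $D$ and the probability space. Along a subsequence they do so almost
everywhere. By Fubini's theorem and (F1), almost every $V$ has the required property.
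\end{proof}

\section{Sufficiency of the condition}
\label{secSUF}

We will cut the half-line into blocks on which $V$ has mass at most one. A block of
length $L$ behaves differently for $\im z\gg1/L$ and for $\im z\ll1/L$, and we begin
with one lemma for each case.

In both lemmas $\lam\in\B_M$, $\psi$ is tame, $J=(m,m']\subset\N$, $L=|J|$, and
$\sum_J|V|\le1$. We take $W=\zeta-V$ with $y=\im\zeta>0$, and let $\Phi$ be the map
$x_m=\Phi(x_{m'})$ given by \eqref{step}. For $m\le l\le m'$ put
\[
S_l=\sum_{m<j\le l}\psi(j)^2,\qquad S_l^V=\sum_{m<j\le l}V(j)\psi(j)^2 .
\]
With the weights $\mu_l=1/L+|V(l)|+\delta_{lm'}$, whose sum over $J$ is at most $3$, let
\be\label{rho}
\rho_+^2=\sum_{l\in J}\mu_l\Big(|S_l^V|^2+\frac{|S_l|^2}{L(l-m)}\Big),\qquad
\rho^2=\rho_+^2+\rho_-^2+\frac1{L^2}+\sum_JV^2,
\ee
where $\rho_-$ is the mirror image of $\rho_+$.

\begin{lemma}\label{lemhigh}
There are $y_0>0$ and a compact set $\K\subset\C_+$ such that the following holds if
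$|V|\le y_0$ on $J$, $1/L\le y\le y_0$, and $|\zeta|\le8y$. We have
$\Phi(\C_+)\subset\K$ and
\be\label{contr}
d(\Phi x,\Phi x')\le C\e^{-cyL}d(x,x').
\ee
With $\sigma_l=y|S_l|+|S_l^V|$,
\begin{multline}\label{raw}
d(\Phi x,\om_m)\le C\e^{-cyL}\big(d(x,\om_{m'})+\sigma_{m'}\big)\\
+C\sum_{l\in J}(y+|V(l)|)\,\e^{-cy(l-m)}\big(\sigma_l+y+|V(l)|\big).
\end{multline}
Consequently,
\be\label{dev}
d(\Phi x,\om_m)\le C\e^{-cyL}d(x,\om_{m'})+CyL\rho .
\ee
The mirror images hold for the map $x\mapsto\ol{\Phi^{-1}(\ol x)}$.
\end{lemma}

\begin{proof}
Divide $J$ into intervals $I$ with $1\le y|I|\le3$. Since $\sum_I|W|\le25$, the
quantities $|A_n|^2+|B_n|^2$ and $|u(n)|^2+|u(n+1)|^2$ are all comparable as $n$ runs
through $I$. By \eqref{step}, $[u]$ increases by at least $c(|A|^2+|B|^2)$ when we cross
$I$ from right to left. So $[u]_{m'}>0$ implies $|X_m|\le1-c$ and
$|A_m|^2\ge[u]_m\ge c\,\e^{cyL}|A_{m'}|^2$. For two solutions we have
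$X_m-X_m'=(X_{m'}-X_{m'}')A_{m'}A_{m'}'/(A_mA_m')$, and \eqref{contr} follows.

Since $|X_l|<1$, equation \eqref{voc} gives
\[
X_{l-1}=(1+\I W|\psi|^2)X_l-\frac W{2\I}\big(\psi^2+\ol\psi{}^2X_l^2\big)+O(|W|^2),
\]
with $W$ and $\psi$ evaluated at $l$. For small $y_0$ the products
$\Pi_l=\prod_{m<j\le l}(1+\I W|\psi|^2)$ satisfy $|\Pi_l|\le C\e^{-cy(l-m)}$, and
\[
X_m=\Pi_{m'}X_{m'}-\frac1{2\I}\sum_{l\in J}W\big(\Pi_l\psi^2+\Pi_lX_l^2\ol\psi{}^2\big)
+O\Big(\sum_{l\in J}|\Pi_l||W|^2\Big).
\]
The increments of $\Pi_l$ and $\Pi_lX_l^2$ are $O(|W(l)|\e^{-cy(l-m)})$. The partial
sums of $W\psi^2$ and $W\ol\psi{}^2$ are $O(\sigma_l)$, because $V$ is real. Summation
by parts gives \eqref{raw}.

To deduce \eqref{dev}, note that
\[
y^2\sum_{l\in J}\e^{-cy(l-m)}|S_l|\le Cy\Big(\sum_{l\in J}\frac{|S_l|^2}{l-m}\Big)^{1/2}
\le CyL\rho .
\]
The other terms involving $\sigma_l$ are bounded by
$CyL\sum\mu_l(|S_l|/L+|S_l^V|)\le CyL\rho$. The remaining ones are bounded by
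$Cy+C\sum_JV^2\le CyL\rho$.
\end{proof}

For $x\in\C_+$ let $\Gamma(x)=\log([u]_m/[u]_{m'})\ge0$, where $x_{m'}(u)=x$.

\begin{lemma}\label{lemlow}
Suppose $|\zeta|L\le2\Lambda$, and allow constants to depend on $\Lambda$. Let $w\in\K$
and $\delta=\rho+d(w,\om_{m'})$. Then $\Phi w$ lies in a fixed compact subset of $\C_+$,
$d(\Phi w,\om_m)\le C\delta$, and
\be\label{Gamma}
\Gamma(x)\ge\Gamma(w)-C\delta^2\quad\text{for all }x\in\C_+.
\ee
\end{lemma}

\begin{proof}
Let $T^n$ be the product of the matrices \eqref{voc} over $(n,m']$. As
$|W(l)|\le C\mu_l$, the $T^n$ are bounded and $\|T^l-T^{l-1}\|\le C|W(l)|$. This gives
the first claim and $\Gamma(w)\le C$. Put $s_n=|S_n|/L+|S_n^V|$, so that
$\sum\mu_ls_l\le C\rho$. From
\[
T^n_{21}=-\frac1{2\I}\sum_{l>n}W(l)\big(\psi(l)^2T^l_{11}+|\psi(l)|^2T^l_{21}\big)
\]
and summation by parts we obtain $|T^n_{21}|\le C(\rho+s_n)+C\sum_{l>n}\mu_l|T^l_{21}|$.
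The same holds for $T^n_{12}$. By Gronwall's lemma,
\be\label{off}
|T^n_{21}|+|T^n_{12}|\le C(\rho+s_n).
\ee
Since $s_m=0$ and $|T^m_{11}|\ge1$, we get $d(\Phi\om_{m'},\om_m)\le C\rho$ and hence the
second claim.

For \eqref{Gamma} we may assume that $\delta$ is small. The solutions with
$(A_{m'},B_{m'})=(1,0)$ and $(0,1)$ are $u_i(n)=T^n_{1i}\psi(n)+T^n_{2i}\ol{\psi(n)}$,
$i=1,2$. Their Gram matrix $\mathsf G_{ij}=\sum_J\ol{u_i}u_j$ satisfies
$cL\le\mathsf G_{ii}\le CL$. Moreover,
\[
\mathsf G_{12}=\sum_{n\in J}\ol{T^n_{11}}\,T^n_{22}\,\ol{\psi(n)}^2+O(L\rho)=O(L\rho)
\]
by \eqref{off} and another summation by parts. If $X$ is the coordinate of $x$, then
\eqref{step} gives
\[
\e^{\Gamma(x)}=1+y\,\frac{\mathsf G_{11}+2\re(\mathsf G_{12}X)+\mathsf G_{22}|X|^2}{1-|X|^2}.
\]
For $0\le\tau\le1/2$ we have $1-2\tau|X|\ge(1-2\tau^2)(1-|X|^2)$. With
$\tau=|\mathsf G_{12}|/\mathsf G_{11}$ this shows that the fraction is at least
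$\mathsf G_{11}-CL\rho^2$ for every $x$. For $x=w$ it is at most
$\mathsf G_{11}+CL\delta^2$. Since $yL\le2\Lambda$, \eqref{Gamma} follows.
\end{proof}

\begin{theorem}\label{thmsuf}
Let $1<p\le2$. If $A\subset\B$ satisfies Hypothesis~\ref{H}, then $A$ is $p$-stable.
\end{theorem}

\begin{proof}
We may assume $A\subset\B_M$. Fix a real $V\in\ell^p$. Enlarge $\K$ so that $\I\in\K$,
and choose $C_0\ge1$ with $-\log(1-d^2)\le C_0d^2$ on $\K\times\K$. Then choose
$\Lambda\ge2$ so large that the factors $C\e^{-cyL}$ in \eqref{contr} and \eqref{dev}
are at most $q:=1/(6\sqrt{C_0})$ for $yL\ge\Lambda$. From now on constants may depend on
$\Lambda$.

\smallskip
\emph{Step 1: The blocks.} Let $\ti V(n)=|V(n)|+(1+|n|)^{-1}$. For large $n$ let $R(n)$
be the largest integer $R$ with $\sum_{|j-n|\le R}\ti V(j)\le1$. Then $R(n)\to\infty$
and $|R(n+1)-R(n)|\le1$. Also $1/R$ is bounded by a multiple of the Hardy--Littlewood
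maximal function of $\ti V$, so $1/R\in\ell^p$. Starting from a large $n_0$, put
\[
L_k=\lfloor R(n_{k-1})/2\rfloor,\qquad n_k=n_{k-1}+L_k,\qquad J_k=(n_{k-1},n_k].
\]
On $J_k$ the function $R$ is comparable to $L_k$. Therefore
\[
\sum_{J_k}|V|\le1,\qquad\tfrac13\le L_{k+1}/L_k\le3,\qquad\sum_kL_k^{1-p}<\infty.
\]
We take $n_0$ so large that $|V|\le y_0$ on all blocks and $\Lambda/L_k\le y_0/3$.

Let $\rho_k(\lam)$ be the quantity \eqref{rho} for $J_k$ and $\psi=\psi_{J_k}$, increased
by $d(\psi_{J_k},\psi_{J_{k+1}})$. We claim that
\be\label{sumrho}
\sum_k\rho_k(\lam)^2<\infty\quad\text{for a.e. }\lam\in A.
\ee
Indeed, $\rho_+^2$ is a weighted sum of the numbers $|r_J(U)|^2$ with
$U=V\chi_{(m,l]}$ and $U=\chi_{(m,l]}/\sqrt{L(l-m)}$. The latter sequence has
$\|U\|_1\le1$ and $\|U\|_p^p\le L^{1-p}$, since $p\le2$. So Lemma~\ref{lemav} applies to
$\rho_+$, and likewise to $\rho_-$. With $I=J_k\cup J_{k+1}$, \eqref{cmp1} gives
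\[
d(\psi_{J_k},\psi_{J_{k+1}})\le C|r_I(e_{J_k})|+C|r_I(e_{J_{k+1}})|,
\]
and Hypothesis~\ref{H} applies for even and odd $k$ separately. This proves
\eqref{sumrho}. Put $\rho_0=1$ and $\hr_k=\sum_{l\ge0}2^{-|k-l|}\rho_l$. Then $\hr$ is
square summable whenever $\rho$ is, and $\hr_{k\pm1}\le2\hr_k$.

\smallskip
\emph{Step 2: A holomorphic function.} For $z\in\C_+$ let $\Phi_k$ be the map
$x_{n_k}\mapsto x_{n_{k-1}}$ for solutions of $Hu=zu$. Let $\ti\Phi_k$ be the same map
with $z$ replaced by $z+\I\Lambda/L_k$. In the rest of this proof the subscript $k$
refers to the site $n_k$. Let $x_k=x_{n_k}(u_+(z))$, and define
\begin{gather*}
w_k=\lim_{N\to\infty}\ti\Phi_{k+1}\cdots\ti\Phi_N(\I),\qquad
v_0=-\I,\qquad v_k=\ti\Phi_k^{-1}v_{k-1},\\
w_{k-1}^*=\Phi_kw_k,\qquad v_k^*=\Phi_k^{-1}v_{k-1}.
\end{gather*}
Locally uniformly in $z$, two steps of \eqref{step} map $\C_+$ into a compact subset of
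$\C_+$, and two inverse steps do the same for $\C_-$. Hence the limit exists, and the
points $x_k$, $w_k$, $w_k^*$, $\ol{v_k}$, $\ol{v_k^*}$ stay in a compact subset of
$\C_+$. Also $\Phi_k(\C_+)$ has exponentially small diameter in terms of $L_k$. The
Schwarz--Pick lemma in the variable $z$ now gives
$|x_k-w_k|+|v_k^*-v_k|=O(1/L_k)$, locally uniformly in $z$. Put
\[
F_k=\log\frac{(x_k-v_k^*)(w_k-v_k)}{(w_k-v_k^*)(x_k-v_k)}
=\log\Big(1+\frac{(x_k-w_k)(v_k^*-v_k)}{(w_k-v_k^*)(x_k-v_k)}\Big),
\]
using the principal logarithm of each of the four factors, all of which lie in $\C_+$.
Then $F_k=O(L_k^{-2})$, so $F=\sum_{k\ge1}F_k$ is holomorphic in $\C_+$. It does not
depend on $\lam$. Finally, let
\[
E_k(x)=-\log\big(1-d(x,\ol{v_k})^2\big)=\log\frac{|x-v_k|^2}{4\im x\,|\im v_k|}\ge0.
\]
We will show that for $\lam\in A$ satisfying \eqref{sumrho},
\be\label{key}
2\re F(z)\ge E_0(x_0)-C\sum_k\hr_k(\lam)^2,\qquad
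z\in\mathcal C_\lam,\quad y=\im z\le\Lambda/L_1.
\ee
By (F2), $F$ then has a finite nontangential limit a.e.\ on $A$. At such points
\eqref{key} shows that $x_0(\lam+\I y)$ stays in a compact subset of $\C_+$ as
$y\downarrow0$. So almost all of them lie in $\Sigma_+(H)$, which proves the theorem.

\smallskip
\emph{Step 3: Location of $w_k$ and $v_k$.} Fix $\lam$ and $z$ as in \eqref{key}. Let
$\om_k$ and $\om'_{k-1}$ be the values of $x(\psi_{J_k})$ at $n_k$ and $n_{k-1}$, and
let $\om_0=\om_0'$. Then $d(\om_k,\om_k')\le\rho_k$. Put $\eta_k=yL_k+\Lambda$, so that
consecutive $\eta_k$ differ by a factor of at most $3$. Lemma~\ref{lemhigh} applies to
every $\ti\Phi_k$. It gives $w_k,\ol{v_k}\in\K$ and
\[
\frac{d(w_{k-1},\om_{k-1})}{\eta_{k-1}}\le\frac12\,\frac{d(w_k,\om_k)}{\eta_k}
+C(\rho_k+\rho_{k-1}),
\]
with $\eta_0=\eta_1$. The mirror inequality holds for $\ol{v_k}$. Iterating both, we find
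\be\label{frames}
d(w_k,\om_k)+d(\ol{v_k},\om_k)\le C\eta_k\hr_k,
\ee
and the same with $\om_k'$ in place of $\om_k$.

\smallskip
\emph{Step 4: Short blocks.} Call $J_k$ short if $yL_k\le\Lambda$, and long otherwise.
Let $J_k$ be short. Let $u$ and $\phi$ solve $Hu=zu$ on $J_k$, where $\phi$ corresponds
to $v_{k-1}$ at the left end and hence to $v_k^*$ at the right end. Constancy of their
Wronskian says that
\[
\frac{|x_n(u)-x_n(\phi)|^2}{\im x_n(u)}\,[u]_n\,|\phi(n)|^2
\]
is independent of $n$. Apply this with the values $x_k$ and $w_k$ for $u$ at the right
end, and divide. With $\Gamma_k$ denoting the function $\Gamma$ of $J_k$, we obtain
\[
2\re F_k=E_{k-1}(x_{k-1})-E_k(x_k)+E_k(w_k)-E_{k-1}(w_{k-1}^*)
+\Gamma_k(x_k)-\Gamma_k(w_k).
\]
By Lemma~\ref{lemlow} and \eqref{frames}, $E_{k-1}(w^*_{k-1})\le C\hr_k^2$ and
$\Gamma_k(x_k)-\Gamma_k(w_k)\ge-C\hr_k^2$. Hence
\be\label{short}
2\re F_k\ge E_{k-1}(x_{k-1})-E_k(x_k)-C\hr_k^2.
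\ee

\smallskip
\emph{Step 5: Long blocks.} Let $J_k$ be long. Keep $w_k$ fixed, and consider the disc
coordinate of its image under the block map at the energy $\lam+\zeta'$. This is
holomorphic in $\zeta'$. Let $\zeta'$ be within $y/2$ of the segment from $z-\lam$ to
$z-\lam+\I\Lambda/L_k$. Then $y/2\le\im\zeta'\le3y$ and $|\zeta'|\le8\im\zeta'$, so the
coordinate is bounded by $CyL_k\hr_k$, by \eqref{dev} and \eqref{frames}. By Cauchy's
estimate its derivative on the segment is at most $CL_k\hr_k$. The same argument applies
to the inverse map and $v_{k-1}$. All points concerned, or their conjugates, lie in
$\K$, so
\[
d(w_{k-1}^*,w_{k-1})+|v_k^*-v_k|\le C\hr_k.
\]
Put $f_k=d(x_k,w_k)$. From \eqref{contr} and the two expressions for $F_k$, the first of
which shows that $|\e^{F_k}|\ge c$, we get
\be\label{long}
f_{k-1}\le qf_k+C\hr_k,\qquad|\re F_k|\le C\hr_kf_k.
\ee

\smallskip
\emph{Step 6: Summation.} Let $\Theta_k=E_k(x_k)$ if $n_k$ is an end of a short block,
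and $\Theta_k=f_k^2$ otherwise. In the first case $d(w_k,\ol{v_k})\le C\hr_k$ by
\eqref{frames}. If $J_k$ is long, then $x_{k-1}\in\K$, and in either case
\[
\Theta_k\ge\tfrac12f_k^2-C\hr_k^2,\qquad
\Theta_{k-1}\le2C_0f_{k-1}^2+C\hr_k^2\le\tfrac14f_k^2+C\hr_k^2.
\]
Here we used \eqref{long} and $4C_0q^2\le1/4$. Since also
$2\re F_k\ge-\frac14f_k^2-C\hr_k^2$, we conclude that
\[
2\re F_k\ge\Theta_{k-1}-\Theta_k-C\hr_k^2.
\]
For short blocks this is \eqref{short}. The block $J_1$ is short, so
$\Theta_0=E_0(x_0)$. For large $k$ all blocks are long and $\Theta_k=f_k^2\to0$. Summing
over $k$ gives \eqref{key}.
\end{proof}

\section{Recurrent backgrounds}
\label{secREC}

Let $\B'\subset\B$ be the set of $\lam$ for which all solutions of $H_0u=\lam u$ are
bounded on $\Z$. For such $\lam$ the preceding estimates hold on all intervals of $\Z$.
In this section and the next, $u_\pm(z)$ and the Green function $G(z,n,j)$ belong to
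$H_0$, and
\[
x_n^\pm(z)=x_n(u_\pm(z)),\qquad\eps_n(z)=d\big(x_n^+(z),\ol{x_n^-(z)}\big).
\]
Recall that $G(z,n,n)=(x_n^--x_n^+)^{-1}$. We first give a way of checking
Hypothesis~\ref{H}.

\begin{lemma}\label{lemlin}
Let $1<p\le2$ and $A\subset\B'$. Suppose that for every real $V\in\ell^p$,
\be\label{epscond}
\limsup_{z\to\lam,\ z\in\mathcal C_\lam}\ \sum_n\frac{V(n)^2\eps_n(z)^2}{\im z+|V(n)|}
<\infty\quad\text{for a.e. }\lam\in A.
\ee
Then $A$ is $p$-stable. In particular, this is so if for a.e.\ $\lam\in A$ we have
$\sup_n\eps_n(z)=O((\im z)^{(p-1)/2})$ as $z\to\lam$ in $\mathcal C_\lam$.
\end{lemma}

\begin{proof}
The last claim follows from $y+|V|\ge y^{p-1}|V|^{2-p}$. For the first, let $(J,U)$ be a
test pair with $J=(m,m']$. Define
\begin{gather*}
f_n=\sum_{j>n}U(j)\frac{u_+(j)^2}{u_+(n)^2},\qquad h_n=\frac{|f_n|^2}{(2\im x_n^+)^2},\\
Q_n=-2U(n)\sum_{j>n}U(j)G(z,n,j)^2=-\frac{2U(n)f_n}{(x_n^+-x_n^-)^2}.
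\end{gather*}
Let $\lam\in\B'$, and let $z\in\mathcal C_\lam$ with $y=\im z$ small. Then
$x_n^+,\ol{x_n^-}\in\K$ by Lemma~\ref{lemhigh} with $V=0$. By \eqref{step},
\[
h_{n-1}=\Big(1+\frac y{\im x_n^+}\Big)^{-2}\frac{|f_n+U(n)|^2}{(2\im x_n^+)^2}.
\]
Since $-(x_n^+-x_n^-)^{-2}=(2\im x_n^+)^{-2}+O(\eps_n)$ and
$|f_n|\le Ch_{n-1}^{1/2}+|U(n)|$, we obtain
\[
\re Q_n\ge h_{n-1}-h_n+cyh_{n-1}-C\eps_n|U(n)|h_{n-1}^{1/2}-CU(n)^2.
\]
Let $\kappa_n=1+\sum_{j\le n}|U(j)|\in[1,2]$ and $Q_{J,U}=\sum_J\kappa_nQ_n$. As
$h_{m'}=0$, we have $\sum_J\kappa_n(h_{n-1}-h_n)=h_m+\sum_J|U(n)|h_{n-1}$. Completing
the square in $h_{n-1}^{1/2}$ gives
\be\label{Qlow}
\re Q_{J,U}\ge h_m-C\sum_{n\in J}\Big(\frac{U(n)^2\eps_n^2}{y+|U(n)|}+U(n)^2\Big).
\ee

Now let $(J_k,U_k)$ be $p$-admissible. On $\C_+$ we have
$|Q_{J,U}|\le4\|U\|_2^2/y^2$, so $\sum_kQ_{J_k,U_k}$ is holomorphic there. By
\eqref{Qlow}, \eqref{epscond} for $V=\sum U_k$, and (F2), it has a finite nontangential
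limit a.e.\ on $A$. For a.e.\ $\lam\in A$ let $\psi$ be the normalized solution with
$x_n(\psi)=x_n^+(\lam+\I0)$. It is tame, and $h_m\to\frac14|\sum U\psi^2|^2$ as
$z\to\lam$. So \eqref{Qlow} and Fatou's lemma give $\sum_k|\sum U_k\psi^2|^2<\infty$
a.e.\ on $A$. The same holds with $e_{J_k}$ in place of $U_k$. By \eqref{cmp2},
Hypothesis~\ref{H} is satisfied.
\end{proof}

Letting $m'\to\infty$ in \eqref{raw} with $V=0$, and using also the mirror image, we
find for $\lam\in\B'$, any normalized $\psi$, and $z\in\mathcal C_\lam$ near $\lam$,
\be\label{epspsi}
\eps_n(z)\le Cy+Cy^2\sum_{j\ge1}\e^{-cyj}
\Big(\Big|\sum_{i=n+1}^{n+j}\psi(i)^2\Big|+\Big|\sum_{i=n-j+1}^{n}\psi(i)^2\Big|\Big).
\ee
The constants depend on $M$ and on the bound for $\psi$.

Call $H_0$ \emph{recurrent} if $a(\cdot+n_j)\to a$ and $b(\cdot+n_j)\to b$ pointwise on
$\Z$ for some sequence $n_j\to+\infty$. Almost periodic operators are recurrent, and so
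is almost every member of an ergodic family. For recurrent $H_0$ we have $\B'=\B$.

\begin{theorem}\label{thmrec}
Let $H_0$ be recurrent, let $1<p\le2$, and let $A\subset\B$ be measurable. Then $A$ is
$p$-stable if and only if for every $\eps>0$ there are a set $K\subset A$ with
$|A\setminus K|<\eps$, a constant $C$, and a measurable family of normalized solutions
$\psi(\lam,\cdot)$, $\lam\in K$, such that
\begin{align}\label{T1}
\int_K\Big|\sum_{n\in J}\psi(\lam,n)^2\Big|^2d\lam&\le C|J|^{3-p}
&&\text{for all intervals }J,\text{ if }p<2,\\ \label{bessel}
\int_K\Big|\sum_nU(n)\psi(\lam,n)^2\Big|^2d\lam&\le C\|U\|_2^2
&&\text{for all finitely supported }U,\text{ if }p=2.
\end{align}
If $A\subset\B'$, the condition is sufficient without recurrence.
\end{theorem}

\begin{proof}
We start with sufficiency. Shrinking $K$ slightly, we may assume that the transfer
matrices and $\psi$ are bounded on $\Z$ uniformly for $\lam\in K$. If $p=2$, then
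\eqref{cmp2} and \eqref{bessel} give $\int_K|r_J(U)|^2\le C(\|U\|_2^2+|J|^{-1})$, and
Hypothesis~\ref{H} follows. Let $p<2$. By \eqref{epspsi}, \eqref{T1}, and Minkowski's
inequality, the supremum of $\eps_n(z)$ over $z\in\mathcal C_\lam$ with $t\le\im z\le2t$
has $L^2(K)$ norm at most $Ct^{(p-1)/2}$, for small $t$. Therefore
\[
\int_K\sup_{z\in\mathcal C_\lam,\ \im z\le y_0/2}
\frac{V(n)^2\eps_n(z)^2}{\im z+|V(n)|}\,d\lam
\le C\sum_{t=2^{-j}}\frac{V(n)^2t^{p-1}}{t+|V(n)|}\le C|V(n)|^p,
\]
where the last step uses $1<p<2$. So Lemma~\ref{lemlin} applies.

For necessity we may assume $A\subset\B_M$. Hypothesis~\ref{H} holds by
Theorem~\ref{thmnec}. Consider the functions
\[
\frac{|r_J(U,\cdot)|^2}{|J|^{1-p}+\|U\|_p^p},\qquad(J,U)\text{ a test pair in }\Z.
\]
We claim that their convex hull is bounded in measure on $A$. If not, it contains
functions $\phi_j$ with $\inf_j|\{\phi_j>4^j\}|>0$, and then $\sum2^{-j}\phi_j=\infty$
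on a set of positive measure. Hence there are test pairs $(J_i,U_i)$ and $\pi_i>0$ with
$\sum\pi_i(|J_i|^{1-p}+\|U_i\|_p^p)<\infty$ and $\sum\pi_i|r_{J_i}(U_i)|^2=\infty$ on
that set. Splitting terms, we may assume $\pi_i\le1$. By recurrence we can translate the
pairs to disjoint intervals in $\N$ while changing $|r_{J_i}(U_i)|^2$ by at most
$2^{-i}$ on $\B_M$. This contradicts Lemma~\ref{lemav}.

A convex set of nonnegative functions which is bounded in measure is bounded in $L^1$
for some equivalent probability measure \cite[Lemma~2.3]{bs}. So there is $K\subset A$
with $|A\setminus K|<\eps$ and
\be\label{nik}
\int_K|r_J(U)|^2d\lam\le C\big(|J|^{1-p}+\|U\|_p^p\big)
\ee
for all test pairs. Let $I_j=[-2^j,2^j]$. Taking $J=I_{j+1}$ and $U=e_{I_j}$ and using
\eqref{cmp1}, we get $\int_Kd(\psi_{I_j},\psi_{I_{j+1}})^2\le C2^{j(1-p)}$. Hence
$\psi_{I_j}$ converges to a normalized solution $\psi$ a.e.\ on $K$. With $J=I_j$ and
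$j\to\infty$, \eqref{nik} becomes $\int_K|\sum U\psi^2|^2\le C\|U\|_p^p$ for real
finitely supported $U$ with $\|U\|_1\le1$. The choice $U=e_J$ gives \eqref{T1}. For
$p=2$, homogeneity gives \eqref{bessel}.
\end{proof}

\section{Reflectionless backgrounds}
\label{secGAP}

Recall that $H_0$ is reflectionless on a set $E$ if
$x_n^+(\lam+\I0)=\ol{x_n^-(\lam+\I0)}$ for a.e.\ $\lam\in E$. Periodic and quasi-periodic
finite-gap operators are reflectionless on their spectra. Here we allow infinitely many
gaps.

\begin{theorem}\label{thmgap}
Let $1<p\le2$. Suppose $H_0$ is reflectionless on $E=\sigma(H_0)$ and the lengths $g_j$
of the bounded gaps of $E$ satisfy
\be
\sum_jg_j^{2/(p+1)}<\infty.
\ee
Then almost every point of $E$ lies in $\B'$, and $\Sigma_\pm(H_0+V)=E$ up to null sets
for every real $V\in\ell^p$.
\end{theorem}

\begin{proof}
Let $s=(p+1)/2$. Place the mass $g_j^{1/s}$ at both ends of the $j$-th gap. This is a
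finite measure, so for a.e.\ $\lam\in E$ the interval $(\lam-\delta,\lam+\delta)$ has
mass $O(\delta)$. As $s>1$, this implies
$|(\lam-\delta,\lam+\delta)\setminus E|\le C\delta^s$. Fix such a $\lam$, allow
constants to depend on it, and let $z\in\mathcal C_\lam$ with $y=\im z\le1$. As $1<s<2$,
the harmonic measure $\varpi(z)$ of $\R\setminus E$ is at most $Cy^{s-1}$, and
$|t-\lam|^{-1}$ is locally integrable on $\R\setminus E$.

Let $\mathsf g$ be an automorphism of $\C_+$. Then $\mathsf gx_n^+-\mathsf gx_n^-$ is a
Herglotz function whose argument is $\pi/2$ a.e.\ on $E$. So its argument at $z$ differs
from $\pi/2$ by at most $\pi\varpi(z)/2$. For given $z$ and $n$ choose $\mathsf g$ such
that $\mathsf gx_n^+$ and $\mathsf g\ol{x_n^-}$ have the same imaginary part. Then
\[
\eps_n(z)=\frac{|\re(\mathsf gx_n^+-\mathsf gx_n^-)|}{|\mathsf gx_n^+-\mathsf gx_n^-|}
\le\frac\pi2\varpi(z)\le Cy^{(p-1)/2}.
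\]
Next let $h=x_n^+-x_n^-$ and $\xi(t)=\pi^{-1}\arg h(t+\I0)$. In the representation
\[
\log\frac{h(z)}{h(\I)}=\int_{\R\setminus E}\Big(\frac1{t-z}-\frac1{t-\I}\Big)
\Big(\xi(t)-\frac12\Big)dt
\]
the right-hand side is bounded uniformly in $n$ and $z$. Hence $|h(z)|\ge c$, and so
$\im x_n^+(z)\ge\frac12|h(z)|(1-\eps_n(z))\ge c$ for small $y$. Thus for a.e.\
$\lam\in E$ the normalized solution with $x_n(\psi)=x_n^+(\lam+\I0)$ is bounded on
$\Z$, because $|\psi(n)|^{-2}=\im x_n(\psi)$. Therefore $\lam\in\B'$, and $E$ is
$p$-stable by Lemma~\ref{lemlin}. Conversely, $\Sigma_+(H_0+V)$ lies in the essential
spectrum of $H_0$ up to a null set. The left half-line is treated by reflection.
\end{proof}

The two half-lines may carry different backgrounds. Let $H_0^\pm$ be as in
Theorem~\ref{thmgap}, with spectra $E^\pm$ in arbitrary position, and let $H$ agree with
an $\ell^p$ perturbation of the potential of $H_0^\pm$ near $\pm\infty$. Then the
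absolutely continuous spectrum of the steplike operator $H$ has essential support
$E^+\cup E^-$, with multiplicity two on $E^+\cap E^-$.

Our last result shows that the exponent $2/(p+1)$ cannot be increased, and that the
notions of $p$-stability for different $p$ are all distinct.

\begin{theorem}\label{thmex}
For each $p_0\in(1,2]$ there is a limit-periodic operator $H_0$ with $a\equiv1$ which is
reflectionless on its spectrum $E$, $|E|>0$, and has the following properties.
\begin{enumerate}
\item[(i)] The gap lengths are in $\ell^\tau$ for all $\tau>2/(p_0+1)$. In particular,
$\Sigma_\pm(H_0+V)=E$ up to null sets for every real $V\in\ell^p$, $p<p_0$.
\item[(ii)] For some real $V\in\ell^{p_0}$, the operator $H_0+V$ has no absolutely
continuous spectrum.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $P_0=1$, let $P_k$ be a large multiple of $P_{k-1}$, and put
\[
b=\sum_{k\ge1}\gam_k\chi_{P_k\Z},\qquad\gam_k=P_k^{(1-p_0)/2}\log P_k.
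\]
We require $\log P_k\ge\max(2^k,P_{k-1})$, $P_{k-1}\gam_k\le2^{-k}$,
$\gam_{k+1}\le\gam_k/2$, and one further lower bound on $P_k$ given below. Let $H^{(k)}$
be the periodic operator given by the first $k$ terms, and let $E_k$ be its spectrum.

Regard $H^{(k-1)}$ and $H^{(k)}$ as $P_k$-periodic. Their band edges are the eigenvalues
of the periodic and antiperiodic problems. Each of these two problems is perturbed by a
nonnegative matrix of trace $\gam_k$. Hence $|E_k\triangle E_{k-1}|\le2\gam_k$. So
$E_\infty=\liminf E_k\subset E$ satisfies $|E_k\setminus E_\infty|\le4\gam_{k+1}$, and in
particular $|E|\ge2$. The Hausdorff distance between $E$ and $E_k$ is at most
$2\gam_{k+1}$. Hence $|E\setminus E_k|\le4P_k\gam_{k+1}\to0$ and
$|E\setminus E_\infty|=0$. Being reflectionless on a fixed set is preserved under limits
\cite[Proposition~4.1]{re}. So $H_0$ is reflectionless on each set
$\bigcap_{j\ge k}E_j$, and thus on $E$.

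Consider the gaps of $E$ with length in $(4\gam_{k+1},4\gam_k]$. Their midpoints lie in
distinct gaps of $E_k$, so there are at most $P_k$ of them. They lie within $4\gam_k$ of
$E_{k-1}$, so their total length is at most $8P_{k-1}\gam_k+4\gam_k\le12P_{k-1}\gam_k$.
By H\"older's inequality, for $\tau<1$ they contribute at most
\[
P_k^{1-\tau}(12P_{k-1}\gam_k)^\tau\le(12\log^2P_k)^\tau P_k^{1-\tau(p_0+1)/2}
\]
to $\sum g_j^\tau$. This is summable for $\tau>2/(p_0+1)$. Theorem~\ref{thmgap} now gives
(i), and shows that almost all of $E$ lies in $\B$.

For (ii), choose a compact set $K_k\subset E_{k-1}$ with
$|E_{k-1}\setminus K_k|\le2^{-k}$ on which the discriminant of $H^{(k-1)}$ is not $\pm2$.
For $\lam\in K_k$ the normalized Floquet solution $\phi$ of $H^{(k-1)}$ satisfies
$C_k^{-1}\le|\phi|\le C_k$ and $|\sum_I\phi^2|\le C_k$ for all intervals $I$. Here and
below $C_k$ is independent of $P_k$. Let $n\in P_k\Z\setminus P_{k+1}\Z$ be positive, and put
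\[
L=\lfloor P_k/2\rfloor,\qquad J'=(n-L,n],\qquad J''=(n,n+L],\qquad J=J'\cup J''.
\]
On $J$ the potentials of $H_0$ and $H^{(k-1)}$ differ only by $\gam_k$ at $n$. Let
$\psi'$ and $\psi''$ be the solutions for $H_0$ which equal $\phi$ on $J'$ and $J''$,
respectively. By \eqref{voc}, $d(\psi',\psi'')\ge\gam_k/C_k$. By \eqref{bal},
$d(\psi',\psi_{J'})+d(\psi'',\psi_{J''})\le C_k/P_k$. So if $P_k$ is large enough, then
$d(\psi_{J'},\psi_{J''})\ge\gam_k/\sqrt{\log P_k}$ on $K_k$. Since
$r_J(e_{J'})=-r_J(e_{J''})$, \eqref{cmp1} gives
\[
|r_J(e_{J'},\lam)|^2\ge c(\lam)\,\gam_k^2/\log P_k,\qquad\lam\in K_k\cap\B,
\]
with $c(\lam)>0$ independent of $k$ and $n$.

For each $k$ take $\lceil\gam_k^{-2}\log P_k\rceil$ such pairs $(J,e_{J'})$, with all
intervals disjoint. The $k$-th group contributes $O(1/\log P_k+P_k^{1-p_0})$ to
$\sum(|J|^{1-p_0}+\|e_{J'}\|_{p_0}^{p_0})$, so the family is $p_0$-admissible. It
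contributes at least $c(\lam)$ to $\sum|r_J(e_{J'})|^2$ if $\lam\in K_k\cap\B$. Almost
every $\lam\in E$ lies in $K_k$ for all large $k$. So Theorem~\ref{thmnec} yields
$V\in\ell^{p_0}(\N)$ with $|\Sigma_+(H_0+V)|=0$. Since $b$ is even, the even extension
of $V$ makes $\Sigma_-$ a null set as well.
\end{proof}

\end{document}
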